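\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

\begin{document}
\title[Convergence of discrete Gibbsian line ensembles]{Convergence of discrete Gibbsian line ensembles and strong characterization of the KPZ line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

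\begin{abstract}
We consider line ensembles with the $\mathbf H$-Brownian Gibbs property for $\mathbf H(x)=e^x$. We prove that if the top curve approaches the parabola $-x^2/(2t)$ along some sequence of large scales, then the ensemble is the KPZ$_t$ line ensemble up to an independent affine shift. This proves a conjecture of Dauvergne and Syed.

As an application, we strengthen Wu's tightness theorem for discrete Gibbsian line ensembles to a convergence theorem. We assume only one-point tightness of the top curve around a parabola, and show that the ensemble, recentered by one random constant, converges to the KPZ line ensemble.
\end{abstract}
\maketitle

\section{Introduction}

The height functions of many models in the Kardar--Parisi--Zhang (KPZ) universality class are top curves of families of random curves with a resampling invariance. The basic example at zero temperature is the Airy line ensemble \cite{CH14}, whose curves are locally Brownian bridges conditioned not to meet. Its counterpart at positive temperature is the KPZ$_t$ line ensemble $\cH^t$ of Corwin and Hammond \cite{CH16}. The top curve of $\cH^t$ is the narrow wedge solution of the KPZ equation at time $t$. Its curves may cross at an exponential cost, a rule known as the $\mathbf H$-Brownian Gibbs property with $\mathbf H(x)=e^x$.

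Wu \cite{Wu19} studied discrete ensembles whose Gibbs property approximates this one. The main theorem there assumes four conditions A1--A4 on the Hamiltonians, and that $\cL^N_1(x)+x^2/2$ converges to a stationary process. It concludes that $\cL^N$ is tight and that its subsequential limits have the $\mathbf H$-Brownian Gibbs property. The limits are not identified. Dimitrov \cite{Dim} later proved that such an ensemble is determined by the law of its top curve. This identifies the limit for models whose top curve is already known to converge to the KPZ equation.

More is known at zero temperature. Tightness follows from one-point information on the top curve \cite{BCD,DW}. Aggarwal and Huang \cite{AH} proved that a non-intersecting Brownian Gibbs ensemble with an approximately parabolic top curve is the Airy line ensemble up to an affine shift. Dauvergne and Syed \cite{DS} recently located the high-index curves of $\cH^t$, and conjectured that the theorem of \cite{AH} has an analogue for $\cH^t$ \cite[Section 1.3]{DS}.

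In this paper we prove that conjecture and apply it to the setting of \cite{Wu19}.
\begin{enumerate}
\item An $\mathbf H$-Brownian Gibbs ensemble whose top curve is $-x^2/(2t)+o(x^2)$ is $\cH^t$ plus an independent affine function. It is enough to know this in probability, along one sequence of scales (Theorem~\ref{thm:char}).
\item Under A1--A4 and one-point tightness of $\cL_1^N(x)+x^2/2$, the ensemble $\cL^N-\cL^N_1(0)$ converges to $\cH^1-\cH^1_1(0)$. Under the hypotheses of \cite{Wu19}, $\cL^N$ itself converges to $\cH^1$ plus an independent constant (Theorem~\ref{thm:conv}).
\end{enumerate}
In particular, the stationary process in the hypothesis of \cite{Wu19} must be the one given by the KPZ equation, up to an independent constant.

As in \cite{AH}, we first identify the gaps between curves and then recover the curves. Our treatment of the gaps is different. We couple the ensemble with a KPZ line ensemble by running two Langevin dynamics with the same noise, a device of Funaki and Spohn \cite{FS}. The expected discrepancies between the gaps satisfy an exact elliptic inequality of Kato type, which is a quantitative relative of the gap monotonicity in \cite{AH}. We run De Giorgi's iteration \cite{DG} on this inequality. It shows that if the gaps are approximately ordered on large boxes, then they are exactly ordered everywhere. The gain of integrability needed for the iteration is in the spirit of Fabes and Stroock \cite{FSt}, and we also use Tartar's compensated compactness argument \cite{Tar}. Two probabilistic inputs come from recent work. The use of log-concavity for these ensembles is due to Wu \cite{Wu24}, and the integration by parts identity for exponential gaps is due to \cite{DS}.

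\subsection*{Notation}
For a sequence $(a_k)$ we write $\Delta a_k=a_{k+1}-2a_k+a_{k-1}$. Primes denote derivatives in $x$. Constants $c,C>0$ may change from line to line. They may depend on the curvature $\alpha=1/t$ and on a compact subset of $(0,\infty)$ containing the levels $\la$ in use. The letter $K$ is reserved for constants that are universal or depend only on the constant $C_*$ of Lemma~\ref{lem:point}.

\subsection*{Outline}
Section~\ref{sec:main} states the results. Section~\ref{sec:char} proves Theorem~\ref{thm:char} from two key propositions, which are proved in Section~\ref{sec:key}. Section~\ref{sec:disc} contains the application to discrete ensembles. The appendices treat log-concavity and the coupling.

\section{Gibbsian line ensembles and the main results}\label{sec:main}

\subsection{The $\mathbf H$-Brownian Gibbs property and the KPZ line ensemble}
A line ensemble $\cL=(\cL_k)_{k\ge1}$ is a random element of $C(\N\times\R)$, with the topology of locally uniform convergence. We write
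\[
u_k=\cL_{k+1}-\cL_k,\qquad V_k=e^{u_k},\qquad S_k=\cL_1+\dots+\cL_k,\qquad V_0=S_0=0,
\]
and call the $u_k$ the gaps. Let $\mathcal F_n$ be generated by the values of $\cL$ outside $\{1,\dots,n\}\times(-n,n)$, and let $\cT=\bigcap_n\mathcal F_n$.

\begin{definition}
We call $\cL$ \emph{Gibbs} if the following holds for every $n$. Given $\mathcal F_n$, the law of $\cL_1,\dots,\cL_n$ on $[-n,n]$ is that of independent standard Brownian bridges between their endpoints, reweighted by $\exp(-\sum_{k=1}^n\int_{-n}^nV_k)$.
\end{definition}

This is the $\mathbf H$-Brownian Gibbs property with $\mathbf H(x)=e^x$. We use three known facts about $\cH^t$, $t>0$, normalized as in \cite[Section 2.2]{DS}.
\begin{itemize}
\item[(K1)] $\cH^t$ is Gibbs and $(\cH^t_k(x)+x^2/(2t))_{k\geq1}$ is stationary in $x$. It is the limit in law of $X^N_k(\sqrt{tN}+x)-a_N-b_Nx$, where $X^N$ is the O'Connell--Yor ensemble and $a_N,b_N$ are constants \cite{CH16,Nic}.
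\item[(K2)] $X^N$ is adapted to a Brownian filtration. On $(0,\infty)$ it is a Markov process, namely the Doob transform by the Whittaker function $\psi_0$ of Brownian motion in $\R^N$ killed at rate $\sum_{k<N}e^{x_{k+1}-x_k}$ \cite{OC}.
\item[(K3)] The stationary process $\cH^t_1(x)+x^2/(2t)$ is ergodic \cite{CKNP}.
\end{itemize}

\subsection{Discrete ensembles and assumptions A1--A4}
Let $d_N\downarrow0$, and let $\cL^N$ be indexed by $\N\times d_N\Z$ and linearly interpolated. We assume the $(\dot{\mathbf H}^N,\mathrm H^{\mathrm{RW},N})$-Gibbs property of \cite{Wu19}. That is, given the values outside a rectangle, the curves inside are random walk bridges with step density $\exp(-\mathrm H^{\mathrm{RW},N})$, reweighted by $\exp(-\sum\dot{\mathbf H}^N)$. Each term of the sum depends on two adjacent curves at three adjacent times.

Assumptions A1--A4 are those of \cite[Section 2.3]{Wu19}. In brief, $\dot{\mathbf H}^N$ is monotone and submodular (A1), and $\mathrm H^{\mathrm{RW},N}$ is convex (A2). Sums of $\dot{\mathbf H}^N$ over macroscopic intervals approximate $\int V_k$ (A3), and the bridges admit a KMT coupling with Brownian bridges (A4). We use these assumptions only through the following statement.

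\begin{proposition}[\cite{Wu19}]\label{prop:wu}
Assume A1--A4.
\begin{enumerate}
\item Raising the boundary data of a rectangle raises the curves inside it stochastically.
\item The free bridges converge to Brownian bridges, uniformly for bounded displacements and for lengths in compact subsets of $(0,\infty)$.
\item Suppose that
\begin{equation}\label{eq:suptight}
\lim_{M\to\infty}\sup_{x_0\in\R}\limsup_{N\to\infty}\PP\Big(\sup_{|x-x_0|\le2}|\cL^N_1(x)+x^2/2|>M\Big)=0 .
\end{equation}
Then $\cL^N$ is tight and every subsequential limit is Gibbs.
\end{enumerate}
\end{proposition}

In the numbering of the arXiv version of \cite{Wu19}, part (1) is Lemma 2.17 and part (2) is immediate from A4. Part (3) is Theorem 2.18. That theorem is stated for a top curve with a stationary limit, but its proof uses this hypothesis only for the case $k=1$ of Propositions 3.1 and 3.2, and \eqref{eq:suptight} gives that case.

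\subsection{The main results}

\begin{theorem}\label{thm:char}
Let $t>0$ and let $\cL$ be Gibbs. Suppose there is a deterministic sequence $R_j\to\infty$ such that, for every $x\in\R$,
\begin{equation}\label{eq:hyp}
R_j^{-2}\cL_1(R_jx)\longrightarrow-\frac{x^2}{2t}\quad\text{in probability.}
\end{equation}
Then there are $\cT$-measurable random variables $\mathfrak a,\mathfrak b$ such that the ensemble $\cL_k(x)-\mathfrak a-\mathfrak bx$ is independent of $\cT$ and has the law of $\cH^t$.
\end{theorem}

The conjecture in \cite{DS} assumes that $\cL_1(x)/x^2\to-1/(2t)$ in probability as $|x|\to\infty$, which implies \eqref{eq:hyp} for every sequence $R_j$.

\begin{theorem}\label{thm:conv}
Assume A1--A4, and suppose that
\begin{equation}\label{eq:onept}
\lim_{M\to\infty}\sup_{x\in\R}\limsup_{N\to\infty}\PP\big(|\cL^N_1(d_N\lfloor x/d_N\rfloor)+x^2/2|>M\big)=0 .
\end{equation}
\begin{enumerate}
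\item The sequence $\cL^N$ is tight, and every subsequential limit has the law of $\cH^1+\mathfrak a$ for some random constant $\mathfrak a$ independent of $\cH^1$. In particular, $\cL^N-\cL^N_1(0)$ converges in law to $\cH^1-\cH^1_1(0)$.
\item If $\cL^N_1(0)$ converges in law, then so does $\cL^N$. If $\cL^N_1(0)$ converges in law to $\cH^1_1(0)$, then $\cL^N$ converges in law to $\cH^1$.
\end{enumerate}
\end{theorem}

The hypothesis of \cite{Wu19} on the top curve implies both \eqref{eq:onept} and the convergence of $\cL^N_1(0)$.

\section{Proof of Theorem \ref{thm:char}}\label{sec:char}

\subsection{Regular ensembles}

\begin{definition}
A Gibbs ensemble is \emph{regular} if it has the following properties.
\begin{itemize}
\item[(R1)] Its finite-dimensional marginals are log-concave.
\item[(R2)] If $X=\sum_{i\le n}c_i(\cL_i(x)-\cL_i(y))$, then $\E e^{X-\E X}\le\exp(\frac12|x-y|\sum_i c_i^2)$.
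\item[(R3)] If $Y=\int_IV_k$ for a bounded interval $I$, then $\mu=\E Y<\infty$ and $\E e^{zY}\le(1-z)^{-\mu}$ for all $z<1$.
\end{itemize}
\end{definition}

The next lemma is proved in Appendix~\ref{app:lc}.

\begin{lemma}\label{lem:reg}
Each $\cH^t$ is regular. If $\cL$ is Gibbs, then its conditional law given $\cT$ is almost surely regular.
\end{lemma}

For a regular ensemble we set
\[
\bar u_k=\E u_k,\qquad v_k=\E V_k,\qquad w_k=v_k/k .
\]
By (R1), the means of the curves are finite and continuous in $x$.

\begin{lemma}\label{lem:conc}
Let $\cL$ be regular.
\begin{enumerate}
\item All moments of $V_k(x)$ are locally bounded in $x$. The function $v_k$ is continuous, and $(\E S_k)''=-v_k$.
\item Let $I\ni x$ be an interval of length $\ell$ with $\mu=\int_Iv_k\ge64$, and put $\sigma=\min(1,\sqrt{\ell+1/\mu})$. Then $\E\exp(|u_k(x)-\log v_k(x)|/\sigma)\le Ke^{K\ell}$.
\end{enumerate}
\end{lemma}

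\begin{proof}
Fix any bounded interval $I\ni x$, of length $\ell$. Let $\xi=u_k-\bar u_k$, and let $\nu$ be the probability measure on $I$ with density proportional to $e^{\bar u_k}$. Put $\zeta=\log\int e^{\xi(y)-\xi(x)}\nu(dy)$. With $Y=\int_IV_k$,
\begin{equation}\label{eq:decomp}
u_k(x)=\log Y-\zeta+\bar u_k(x)-\log\int_Ie^{\bar u_k}.
\end{equation}
Jensen's inequality and (R2) give $\E e^{\theta\zeta}\le e^{\theta^2\ell}$ for $|\theta|\ge1$. With (R3), this gives the moment bounds, and hence the continuity of $v_k$.

Let $\phi\in C_c^\infty(\R)$, and add $\theta\phi$ to each of the top $k$ curves. This changes only the gap $u_k$. The Gibbs property and the Cameron--Martin formula give
\[
\E\exp\Big(\theta\int\phi''S_k-\frac{k\theta^2}2\int(\phi')^2-\int(e^{-\theta\phi}-1)V_k\Big)=1 .
\]
By (R2) and (R3) we may differentiate at $\theta=0$. This proves (1).

For (2), let $1\le\theta\le\mu/4$. From $y\le e^{y-1}$ and (R3),
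\[
\E(Y/\mu)^\theta\le e^{-\theta}(1-\theta/\mu)^{-\mu}\le e^{\theta^2/\mu}.
\]
From $Y^{-\theta}=\Gamma(\theta)^{-1}\int_0^\infty z^{\theta-1}e^{-zY}dz$ and (R3),
\[
\E(Y/\mu)^{-\theta}\le\mu^\theta\frac{\Gamma(\mu-\theta)}{\Gamma(\mu)}\le\Big(1-\frac{\theta+1}\mu\Big)^{-\theta}\le e^{4\theta^2/\mu}.
\]
Let $X=\log(Y/\mu)-\zeta$. Since $1\le1/\sigma\le\mu/8$, Cauchy--Schwarz gives $\E e^{|X|/\sigma}\le Ke^{K\ell}$. By \eqref{eq:decomp}, $u_k(x)-\log v_k(x)=X-\log\E e^X$. Finally, $|\log\E e^X|\le\sigma\log\E e^{|X|/\sigma}$ by Jensen's inequality.
\end{proof}

We record two consequences. For a \emph{level} $\la>0$, let $u_k^\la$ be the gaps of $\cH^{1/\la}$ and $V_k^\la=e^{u^\la_k}$. Stationarity and Lemma~\ref{lem:conc}(1) give the identity $\E V^\la_k=\la k$ of \cite{DS}. Taking $\ell=k^{-1/2}$ for large $k$, and $\ell=64/\la$ otherwise, we get
\begin{equation}\label{eq:kpzconc}
\E\exp\big(ck^{1/4}|u^\la_k(x)-\log(\la k)|\big)\le C .
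\end{equation}
By Borel--Cantelli, $u_k^\la(0)-\log(\la k)\to0$ almost surely, which confirms another conjecture in \cite[Section 1.3]{DS}.

For a general regular ensemble, partition $\R$ into cells of length $k^{-1/8}$. Let $\cB_k$ be the union of the cells on which $\int v_k<64k^{1/8}$. Then
\begin{align}
\int_Iw_k\one_{\cB_k}&\le Ck^{-3/4}|I|&&\text{for intervals with }|I|\ge1,\label{eq:bad}\\
\E\exp\big(ck^{1/16}|u_k(x)-\log v_k(x)|\big)&\le C&&\text{for }x\notin\cB_k.\label{eq:good}
\end{align}

The next lemma is proved in Appendix~\ref{app:coup}.

\begin{lemma}\label{lem:kato}
Let $\cL$ be regular and $\la>0$. There is a coupling of $\cL$ and $\cH^{1/\la}$ such that, for each sign $s\in\{+,-\}$, the continuous functions
\[
\gamma_k=\E\big(s(u_k-u_k^\la)\big)_+,\qquad\delta_k=\E\big(s(V_k-V^\la_k)\big)_+
\]
satisfy, in the sense of distributions,
\begin{equation}\label{eq:kato}
\gamma_k''+\Delta\delta_k\ge0\qquad(k\ge1,\ \delta_0=0).
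\end{equation}
\end{lemma}

We fix one such coupling for each $\la$, and write $\gamma^\la_k,\delta^\la_k$ when the level matters. If we set $\gamma_k=\delta_k=0$ for $k\le0$, then \eqref{eq:kato} holds for all $k\in\Z$. Note that $\delta^\la_k\ge s(v_k-\la k)$.

\subsection{Two key propositions}
Let $\alpha=1/t$. For a regular ensemble define $F_0=0$ and
\[
F_k(x)=\E S_k(x)+\frac{\alpha kx^2}2-\sum_{j<k}(k-j)\log(\alpha j),\qquad f_k=F_k/k .
\]
By Lemma~\ref{lem:conc} and Jensen's inequality,
\begin{equation}\label{eq:toda}
f_k''=\alpha-w_k,\qquad\Delta F_k=\bar u_k-\log(\alpha k)\le\log(w_k/\alpha).
\end{equation}
Until the final proof of this section we make the following assumption.
\begin{itemize}
\item[(S)] $\cL$ is regular, and $f_1(\sqrt n\,x)/n\to0$ locally uniformly as $n\to\infty$ along an infinite set $\cN\subset\N$.
\end{itemize}

\begin{proposition}\label{prop:growth}
There is $C_0=C_0(\alpha)$ such that, for every $L>0$, as $n\to\infty$ in $\cN$,
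\[
|f_k(x)|\le C_0k+o(n)\qquad\text{uniformly in }k\le Ln,\ |x|\le L\sqrt n .
\]
\end{proposition}

Given a sign $s$ and a level $\la$, put
\[
g^\la_k=\gamma^\la_k+\frac{\delta^\la_k}{\la k},\qquad U_n(\la)=\frac1{n\ell}\sum_{k\le2n}\int_{-2\ell}^{2\ell}g_k^\la,\quad\text{where }\ell=\sqrt{n/\la}.
\]

\begin{proposition}\label{prop:dg}
Suppose that either $s=+$ and $\la_0>0$, or $s=-$, $\la_0=\alpha$ and $w\le\alpha$ everywhere. There is $\kappa>0$, universal in the first case and depending only on $\alpha$ in the second, such that for every $\eps\in(0,1]$,
\[
\liminf_{n\to\infty}U_n(\la_0)<\kappa\eps\quad\Longrightarrow\quad\delta^{\la}_k\equiv0\ \text{ for all }k,\text{ where }\la=\la_0e^{s\eps}.
\]
\end{proposition}

Both propositions are proved in Section~\ref{sec:key}.

\subsection{Estimates for the coupled gaps}
In the next two lemmas, when $s=-$ we assume that $w\le\alpha$ everywhere and that all levels lie in $[\alpha/e,\alpha]$.

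\begin{lemma}\label{lem:point}
Let $0<\tau\le1$ and $\la'=\la e^{s\tau}$. Write $\gamma=\gamma_k^\la(x)$ and $\hat\delta=\delta_k^\la(x)/(\la k)$.
\begin{itemize}
\item[(a)] With $e_k=Ce^{-ck^{1/4}}$ we have $\min(\gamma-e_k,1)\le C_*\hat\delta$. For $s=-$, $C_*$ depends only on $\alpha$. For $s=+$, $C_*=2$ and in fact $\gamma\le2\hat\delta+e_k$.
\item[(b)] $g^{\la'}_k\le3g^\la_k+Ce^{-c\tau k^{1/4}}$.
\item[(c)] If $s=+$, then $|\gamma-(\log(w_k/\la))_+|+|\hat\delta-(w_k/\la-1)_+|\le Ck^{-1/16}(1+w_k)+Cw_k\one_{\cB_k}$.
\item[(d)] If $k\ge C$ and $\tau\ge k^{-1/32}$, then $g_k^{\la'}\le K\tau^{-1}\gamma\hat\delta+Cw_k\one_{\cB_k}+C/k$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop $k$ and $x$ from $u$ and $V$.

(a) For all real $p,q,b$ we have $(p-q)_+\le e^{-b}(e^p-e^q)_++(b-q)_+$. For $s=+$, take $b=\log(\la k/2)$ and use \eqref{eq:kpzconc}.

For $s=-$, take $b=\log(\la k)-B$. By \eqref{eq:kpzconc} we can choose $B=B(\alpha)\geq2$ so that $q_k=\PP(u^\la<b+1)\le\min(1/8,Ce^{-ck^{1/4}})$ for all $k$. Then $p=\PP(u\le b)$ satisfies $p\le e^B\hat\delta+q_k$. If $p>1/4$, then $e^B\hat\delta>1/8$ and we are done.

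Suppose $p\le1/4$. Markov's inequality and $v_k\le\alpha k$ give $\PP(u\le b+B+3)\ge3/4$. The distribution function of $u$ is log-concave, so $\PP(u\le b-z)\le p\,3^{-z/(B+3)}$ for $z\ge0$. Hence
\[
\gamma\le e^B\hat\delta+\E(b-u)_+\le e^B\hat\delta+(B+3)(e^B\hat\delta+q_k).
\]

(b) Let $b=\log(\la k)+s\tau/2$. The quantity $\E(s(u-b))_+$ does not depend on the coupling. Using the triangle inequality once in each coupling,
\[
\gamma^{\la'}_k\le\gamma^\la_k+\E(s(u^\la-b))_++\E(s(b-u^{\la'}))_+ .
\]
The same holds for $\delta$, with $e^b,V^\la,V^{\la'}$ in place of $b,u^\la,u^{\la'}$. For large $k$, the error terms are controlled by \eqref{eq:kpzconc} and Cauchy--Schwarz. For bounded $k$ they are bounded.

(c) For large $k$ and $x\notin\cB_k$, use \eqref{eq:kpzconc} and \eqref{eq:good}. Otherwise use (a) and $\hat\delta\le w_k/\la$.

(d) There are three cases.

First, let $s\log(w_k/\la)\ge\tau/2$, with $s=-$ or $x\notin\cB_k$. We have $0\le\log(\la k)-\E u^\la\le Ck^{-1/4}$. Also $\log v_k-\bar u_k$ is nonnegative, and is at most $Ck^{-1/16}$ off $\cB_k$. Jensen's inequality therefore gives $\gamma,\hat\delta\ge\tau/4$. So $g^\la_k\le8\tau^{-1}\gamma\hat\delta$, and (b) applies.

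Second, let $s\log(w_k/\la)<\tau/2$ and $x\notin\cB_k$. By \eqref{eq:kpzconc} and \eqref{eq:good}, the event $s(u-u^{\la'})>0$ has probability at most $Ce^{-c\tau k^{1/16}}$. Cauchy--Schwarz gives $g^{\la'}_k\le C/k$.

In the remaining case $x\in\cB_k$, and either $s=+$ or $w_k\ge\la/2$. If $s=+$, then $g_k^\la\le3w_k/\la+e_k$. If $s=-$, then $\hat\delta\le1$, and (a) gives $\gamma\le1+e_k$ or $C_*\hat\delta\ge1$. Thus $g^\la_k\le Cw_k+C_*\gamma\hat\delta$. We conclude by (b).
\end{proof}

\begin{lemma}\label{lem:axis}
Fix $\la$ and $m\ge1$, and let $Q=\sum_{k<m}(1-k/m)\gamma_k$. Suppose that $b>0$, $Q(x_0\pm b)\le A$ and $0<A\le\la b^2/(4C_*)$. Then
\[
Q(x_0)\le\frac{2C_*Am}{\la b^2}+b\int_{x_0-b}^{x_0+b}\frac{\delta_m}m+C .
\]
\end{lemma}

\begin{proof}
Work on $[x_0-b,x_0+b]$. Let $h\le0$ solve $h''=\delta_m/m$ with zero boundary values. Define $P_0,\dots,P_m$ by
\[
P_0=0,\qquad P_m=mh,\qquad-\Delta P_j=\gamma_j-e_j\quad(0<j<m).
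\]
Then $Q\le P_1+|h|+\sum_je_j$. By \eqref{eq:kato}, $P_j''-\delta_j$ is concave in $j$. It vanishes at $j=0$ and $j=m$, so $P_j''\ge\delta_j$. Put
\[
B_j(x)=\frac{Aj}{b^2}\Big((x-x_0)^2+\frac{2C_*(m-j)}\la\Big).
\]
We have $P_j\le B_j$ for $j=0,m$. At $x=x_0\pm b$ we have $P_j\le jQ\le B_j$.

At an interior maximum of $P-B$ we would have $\gamma_j-e_j\ge-\Delta B_j=4C_*A/(\la b^2)$, a number that is at most $1$. Lemma~\ref{lem:point}(a) would give $\delta_j\ge4Aj/b^2>B_j''$. Then $P_j-B_j$ would be strictly convex near that point, which is impossible. So $P\le B$, and we evaluate at $j=1$, $x=x_0$.
\end{proof}

\subsection{The upper bound on the gaps}

\begin{lemma}\label{lem:upper}
Under \textup{(S)}, $w_k(x)\le\alpha$ for all $k$ and $x$.
\end{lemma}

\begin{proof}
Throughout, $s=+$ and $n\in\cN$.

\emph{Step 1: $w$ is bounded.} Test $f_k''=\alpha-w_k$ against a bump function at scale $\sqrt n$. Proposition~\ref{prop:growth} gives $\int_{-2\sqrt n}^{2\sqrt n}w_k\le C_1\sqrt n$ for $k\le2n$ and large $n$, where $C_1=C_1(\alpha)$. Since $g^\la_k\le3w_k/\la+e_k$, we get $U_n(\la)\le6C_1\la^{-1/2}+o(1)$ for $\la\ge1$. For large $\la$, Proposition~\ref{prop:dg} yields $w\le e\la$. So $\la_*=\sup_{k,x}w_k(x)$ is finite. Suppose, for a contradiction, that $\la_*>\alpha$.

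\emph{Step 2: rescaling.} Use coordinates $(y,x)\in(0,\infty)\times\R$ for the index $\lceil ny\rceil$ and the position $x\sqrt{n/\la_*}$. Let $D=(0,2]\times[-4,4]$ and $\eps\in(0,1)$. The bound $w\le\la_*e^{-\eps/2}$ is false, so Proposition~\ref{prop:dg} gives $\liminf U_n(\la_*e^{-\eps})\ge\kappa\eps/2$. By Lemma~\ref{lem:point}(c) and \eqref{eq:bad},
\begin{equation}\label{eq:lowmass}
\liminf_{n}\iint_D\big(\log(w/\la_*)+\eps\big)_+\ge\kappa\eps/6 .
\end{equation}
For $j\ge2$, put $\la_j=\la_*e^{-1/j}$. At a scale $n_j\in\cN$ define
\[
h_j=j\big(\log(w/\la_j)\big)_+\in[0,1],\qquad\gamma^{(j)}=j\gamma^{\la_j},\qquad\delta^{(j)}=\frac{j\,\delta^{\la_j}}{\la_*n_j}.
\]
We choose $n_j\to\infty$ fast enough for two properties to hold. By \eqref{eq:lowmass} with $\eps=1/(ij)$, we can arrange
\begin{equation}\label{eq:hj}
\iint_D(h_j-1+1/i)_+\ge\frac\kappa{7i}\qquad\text{for all }i\le j.
\end{equation}
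By Lemma~\ref{lem:point}(c), \eqref{eq:bad} and the boundedness of $w$, we can arrange that $\gamma^{(j)}-h_j\to0$ and $\delta^{(j)}-yh_j\to0$ in $L^2$ of bounded sets.

Inequality \eqref{eq:kato} says that
\[
m_j=\partial_x^2\gamma^{(j)}+n_j^2\Delta\delta^{(j)}\ge0 .
\]
Testing against cutoff functions shows that the measures $m_j$ have locally bounded mass, uniformly in $j$. Pass to a subsequence along which $h_j$ has a weak limit $h$. Then $0\le h\le1$ and
\begin{equation}\label{eq:subh}
h_{xx}+(yh)_{yy}\ge0 .
\end{equation}

\emph{Step 3: the convergence is strong.} Take $0\le\phi\in C_c^\infty((0,\infty)\times\R)$. Regard $G=\phi\gamma^{(j)}$ and $H=\phi\delta^{(j)}$ as functions on $n_j^{-1}\Z\times\R$. By the product rule, $\partial_x^2G+n_j^2\Delta H$ equals $\phi m_j$ plus terms of the forms $b_0$, $\partial_xb_1$ and a first difference quotient of $b_2$ in $y$. The $b_i$ are bounded in $L^2$, uniformly in $j$.

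Take Fourier transforms, with $\xi\in\R$ dual to $x$ and $|\eta|\le\pi n_j$ dual to $y$. Put $\tilde\eta=2n_j\sin(\eta/2n_j)$ and $\rho^2=\xi^2+\tilde\eta^2$, so that $\rho$ is comparable to $|(\xi,\eta)|$. Then
\[
Z=\xi^2\hat G+\tilde\eta^2\hat H\quad\text{satisfies}\quad|Z|\le C+(1+\rho)b,\qquad\|b\|_2\le C .
\]
Multiply $Z$ by $\overline{\hat H}$ if $\xi^2\ge\tilde\eta^2$, and by $\overline{\hat G}$ otherwise. This gives
\[
\operatorname{Re}\big(\hat G\overline{\hat H}\big)\le2\rho^{-2}|Z|\big(|\hat G|+|\hat H|\big).
\]
So the frequencies $|(\xi,\eta)|>M$ contribute at most $C/M$ to $\iint GH$. On bounded sets of frequencies, $\hat G$ and $\hat H$ converge boundedly to the transforms of $\phi h$ and $\phi yh$. Hence $\limsup\iint\phi^2yh_j^2\le\iint\phi^2yh^2$, and $h_j\to h$ in $L^2_{\rm loc}$. Now \eqref{eq:hj} shows that $\operatorname{ess\,sup}h=1$.

\emph{Step 4: the contradiction.} Let $\psi\ge0$ be smooth and supported in $[-1,1]$, with integral $1$, and let $\psi_L(x)=\psi(x/L)/L$. We have $h_j\le w/\la_j$. In the rescaled coordinates, $\partial_x^2(f/n)=(\alpha-w)/\la_*$. Proposition~\ref{prop:growth} therefore gives, for every $L$ and almost every $y$,
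\begin{equation}\label{eq:dens}
\int\psi_L(x)\big(1-h(y,x)\big)\,dx\ge1-\alpha/\la_*-Cy/L^2 .
\end{equation}
Regard $h$ as a function of $(z,x)\in\R^4\times\R$ through $y=|z|^2/4$. The operator $y\partial_y^2+2\partial_y$ is the radial Laplacian of $\R^4$. So \eqref{eq:subh} says that $h$ is subharmonic away from $\{z=0\}$. This set has codimension four and $h$ is bounded, so $h$ is subharmonic on $\R^5$.

By \eqref{eq:dens}, the integral of $1-h$ over the ball of radius $2L$ about the origin is at least $cL^5$, for every $L$. The mean value inequality on large balls gives $1-h\ge c$ almost everywhere. This contradicts Step 3.
\end{proof}

\subsection{The lower bound and the end of the proof}

\begin{lemma}\label{lem:ident}
Under \textup{(S)}, there is $\mathfrak b\in\R$ such that the ensemble $\cL_k(x)-\cL_1(0)-\mathfrak bx$ has the law of $\cH^t_k(x)-\cH^t_1(0)$.
\end{lemma}

\begin{proof}
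We first show that $U_n(\alpha)\to0$ along $\cN$ for $s=-$. By Lemma~\ref{lem:upper}, each $f_k$ is convex. Proposition~\ref{prop:growth} on $[-L'\sqrt n,L'\sqrt n]$ gives $|f_k'|\le C\sqrt n/L'$ on the middle half of this interval, for $k\le4n$ and large $n$. Since $L'$ is arbitrary, for each fixed $L$ we have
\[
\int_{-L\sqrt n}^{L\sqrt n}(\alpha-w_k)=o(\sqrt n)\qquad\text{uniformly in }k\le4n .
\]
At level $\alpha$, the function $\delta_k$ for $s=-$ is the function $\delta_k$ for $s=+$ plus $\alpha k-v_k$. By Lemma~\ref{lem:point}(c) and \eqref{eq:bad},
\begin{equation}\label{eq:dsmall}
\int_{-L\sqrt n}^{L\sqrt n}\frac{\delta_k}k\le o(\sqrt n)+CL\sqrt n\,k^{-1/16}.
\end{equation}
So the contribution of $\delta$ to $U_n(\alpha)$ tends to zero. For $\gamma$ we have
\[
\gamma_k\le\E|u^\alpha_k-\log(\alpha k)|+\big(\log(\alpha k)-\bar u_k\big)+\E\big(u_k-\log(\alpha k)\big)_+\le C-\Delta F_k .
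\]
Take $m=4n$ in Lemma~\ref{lem:axis}. Since $\sum_{k<m}(1-k/m)\Delta F_k=f_m-f_1$, Proposition~\ref{prop:growth} gives $Q\le Cn$ on any window of order $\sqrt n$, once $n$ is large. Apply Lemma~\ref{lem:axis} with $A=Cn$ and $b=L\sqrt n$, for large $L$. With \eqref{eq:dsmall}, it gives $Q(x_0)\le Cn/L^2+o(n)$ uniformly in $|x_0|\le2\sqrt{n/\alpha}$. Here $C$ does not depend on $L$, and $\sum_{k\le2n}\gamma_k\le2Q$. Thus $U_n(\alpha)\to0$.

By Proposition~\ref{prop:dg}, for each $\la\in[\alpha/e,\alpha)$ we have $V_k\ge V_k^\la$ almost surely in the coupling at level $\la$. Hence $v_k\equiv\alpha k$ and $\E|V_k(x)-V^\la_k(x)|=(\alpha-\la)k$. So the finite-dimensional laws of the gaps of $\cL$ are the limits of those of $\cH^{1/\la}$ as $\la\uparrow\alpha$. This also applies to $\cH^t$, which satisfies (S). Therefore $\cL$ and $\cH^t$ have the same gap law.

Since $v_1\equiv\alpha$, we have $\E[\cL_1(x)-\cL_1(0)]=-\alpha x^2/2+\mathfrak bx$ for some $\mathfrak b$. For $\cH^t$ this constant is zero. The function $\cL_1-S_n/n$ is a fixed linear combination of gaps. By (R2), $(S_n(x)-S_n(0))/n$ has variance at most $|x|/n$. So the centered increment $\cL_1(x)-\cL_1(0)-\E[\cL_1(x)-\cL_1(0)]$ is the $L^2$ limit of centered linear functionals of the gaps. The same functionals serve for $\cH^t$, and the lemma follows.
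\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Pass to a subsequence along which \eqref{eq:hyp} holds almost surely for all rational $x$. Almost every conditional law $\PP^\omega=\PP(\cdot\mid\cT)$ inherits this property, and is regular by Lemma~\ref{lem:reg}. Under $\PP^\omega$, the variance of $\cL_1(R_jx)$ is $O(R_j)$. Hence $R_j^{-2}\E^\omega\cL_1(R_jx)\to-\alpha x^2/2$ for rational $x$. The mean is concave, so the convergence is locally uniform. Thus (S) holds with $\cN=\{\lfloor R_j^2\rfloor\}$.

Lemma~\ref{lem:ident} now applies under $\PP^\omega$. Its constant $\mathfrak b=\frac12\E^\omega[\cL_1(1)-\cL_1(-1)]$ is $\cT$-measurable. Define the $\cT$-measurable variable
\[
\mathfrak a=\mathfrak a(\cL)=\limsup_{T\to\infty}\frac1{2T}\int_{-T}^T\Big(\cL_1(x)+\frac{\alpha x^2}2\Big)dx-\E\cH^t_1(0).
\]
By (K3), $\mathfrak a(\cH^t)=0$ almost surely. The map $\mathcal K\mapsto\mathcal K-\mathfrak a(\mathcal K)$ therefore sends $\cH^t-\cH^t_1(0)$ to $\cH^t$. It sends $\cL-\cL_1(0)-\mathfrak bx$ to $\cL-\mathfrak a-\mathfrak bx$. So the conditional law of $\cL-\mathfrak a-\mathfrak bx$ given $\cT$ is almost surely the law of $\cH^t$.
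\end{proof}

\section{Proof of the two key propositions}\label{sec:key}

\subsection{Proof of Proposition \ref{prop:growth}}
We prove the following local statement, for a small $c_0=c_0(\alpha)$. Suppose that $r\ge1/c_0$ and $|f_1|\le c_0r^2$ on $[x_0-7r,x_0+7r]$. Then
\begin{equation}\label{eq:local}
|f_m(x_0)|\le Cr^2\qquad\text{for all }m\le c_0r^2 .
\end{equation}
The proposition follows by taking $m=k$ and $r^2=(k+\eta n)/c_0$, with $\eta>0$ arbitrarily small. The constants $C$ below do not depend on $c_0$.

\emph{Step 1: an upper bound at selected points.} We claim that every subinterval $I$ of length $r$ contains a point $x$ with
\begin{equation}\label{eq:select}
\max_{k\le m}f_k(x)\le Cc_0r^2 .
\end{equation}
The first part of the argument is modelled on the classical lemma on the logarithmic derivative. Let $x_1$ be the midpoint of $I$, and put $p(z)=r^{-2}f_k(x_1+rz)-\alpha z^2/2$ for $|z|\le1/2$. Then $p''=-w_k$, so $p$ is concave. Hence
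\[
a_1=\frac{|p''|}{1+(p')^2}\quad\text{and}\quad a_2=\frac{|p'|}{1+p^2}
\]
have integrals at most $\pi$ and $2\pi$. Also $1+|p''|\le(1+a_1)(1+a_2)^2(1+p^2)^2$, so $\log w_k\le a_1+2a_2+4|p|$. By \eqref{eq:toda},
\[
\Delta F_k\le q_k+4|f_k|/r^2\quad\text{on }I,
\]
where $q_k\ge0$ has average at most $C$ on $I$. Choose $x\in I$ with $q=\sum_{k<m}q_k(x)\le Cm$.

Work at this point. Fix $k\le m$, and put $Y=\max_{j\le k}|f_j|$ and $D_j=F_j-F_{j-1}$. Then $f_j$ is the average of $D_1,\dots,D_j$. If $c_0\le1/8$, then
\[
D_{i'}-D_i\le q+Y/2\qquad(1\le i\le i'\le k).
\]
Suppose that $Y>2(q+|f_1|)$. Then every $D_i$ is less than $Y$, so $f_j=-Y$ for some $j\le k$. Hence $D_i\le-Y$ for some $i\le j$, and all later $D_{i'}$ with $i'\le k$ are negative. So $F_k\le F_j<0$. In either case $f_k\le2(q+|f_1|)$, which proves \eqref{eq:select}.

\emph{Step 2: an approximate subsolution.} Partition $\R$ into cells of length $\ell_0=384/\alpha$. By Lemma~\ref{lem:conc}(2), there is $C_1$ such that $v_k\le C_1e^{\bar u_k}$ on each cell with $\int v_k\ge64$. So $\varrho_k=(v_k-C_1e^{\bar u_k})_+$ has integral at most $64$ on every cell. Let
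\[
\chi(x)=-\frac{(\ell_0-|x|)_+^2}{4\ell_0},\qquad\tilde F_k=F_k+\chi*\varrho_k,\qquad\tilde F_0=0 .
\]
The distribution $\chi''$ is the unit mass at $0$ minus the uniform probability measure on $[-\ell_0,\ell_0]$. Hence $|\tilde F_k-F_k|\le C$ and $(\chi*\varrho_k)''\ge\varrho_k-\alpha/4$. By \eqref{eq:toda},
\begin{equation}\label{eq:sub}
\tilde F_k''\ge\tfrac34\alpha k-C_2k\,e^{\Delta\tilde F_k}.
\end{equation}

\emph{Step 3: a lower bound at selected points.} Let $x_1$ be one of $x_0\pm5r$. Choose points $x_-\in[x_1-2r,x_1-r]$ and $x_+\in[x_1+r,x_1+2r]$ satisfying \eqref{eq:select}. Fix $\Lambda>0$ with $C_2e^{-2\Lambda}<\alpha/4$, and put
\[
B_k(x)=\frac{\alpha k}4\Big((x-x_1)^2-\frac{r^2}2\Big)-\Lambda k^2 .
\]
Consider $\tilde F-B$ on $\{0,\dots,m\}\times[x_-,x_+]$. It vanishes at $k=0$. If $c_0$ is small, it is nonpositive at $x=x_\pm$ and positive at $(1,x_1)$.

At an interior maximum we would have $\tilde F_k''\le\alpha k/2$ and $\Delta\tilde F_k\le-2\Lambda$, contrary to \eqref{eq:sub}. So the positive maximum is attained at $k=m$. Therefore $f_m\ge-Cr^2$ at some point within distance $2r$ of $x_1$.

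\emph{Step 4: conclusion.} The function $f_m(x)-\alpha(x-x_0)^2/2$ is concave. Step 3, for both choices of $x_1$, gives $f_m\ge-Cr^2$ on $[x_0-3r,x_0+3r]$. Step 1 gives $x\in[x_0+r,x_0+2r]$ with $f_m(x)\le Cr^2$. This $x$ is a convex combination of $x_0$ and $x_0+3r$, with weight at least $1/3$ on $x_0$. Concavity gives $f_m(x_0)\le Cr^2$, and \eqref{eq:local} follows. \qed

\subsection{Proof of Proposition \ref{prop:dg}}
The iteration rests on the following inequality, which requires no relation between $\gamma$ and $\delta$.

\begin{lemma}\label{lem:rh}
Let $1\le a\le2$ and $0<\sigma\le1/4$. Let $\gamma,\delta\ge0$ be bounded measurable functions on $(-a,a)^2$ with $\gamma_{xx}+\delta_{yy}\ge0$, and put $U=\iint(\gamma+\delta)$. With all variables restricted to $(-a+\sigma,a-\sigma)$,
\[
\operatorname*{ess\,sup}_x\int\gamma\,dy+\operatorname*{ess\,sup}_y\int\delta\,dx\le K\sigma^{-1}U,\qquad\iint\gamma\delta\le K\sigma^{-4}U^2 .
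\]
\end{lemma}

\begin{proof}
By mollification we may assume that $\gamma$ and $\delta$ are smooth. Let $\psi(y)$ be a cutoff at scale $\sigma$, and let $\Gamma(x)=\int\psi\gamma\,dy$. Then $\Gamma''\ge-\int|\psi''|\delta\,dy$, so $\int(\Gamma'')_-\le K\sigma^{-2}U$. Comparing $\Gamma(x)$ with its average over $[x-\sigma/4,x+\sigma/4]$ gives $\Gamma(x)\le K\sigma^{-1}U$. The bound for $\delta$ is symmetric.

Next, let $0\le\phi\le1$ be a cutoff equal to $1$ on the smaller square and supported in $(-a+\sigma/2,a-\sigma/2)^2$. Put
\[
G=\phi\gamma,\qquad H=\phi\delta,\qquad A=\int_{-\infty}^yG\,dy',\qquad B=\int_{-\infty}^xH\,dx'.
\]
Two integrations by parts give $\iint A_xB_y=\iint GH$, and $A_xB_y$ is supported in the square. Moreover, $A_x+B_y$ is the integral over $(-\infty,x)\times(-\infty,y)$ of
\[
G_{xx}+H_{yy}=\phi(\gamma_{xx}+\delta_{yy})+2(\phi_x\gamma)_x+2(\phi_y\delta)_y-\phi_{xx}\gamma-\phi_{yy}\delta .
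\]
The first term is nonnegative, with total integral $\iint(\phi_{xx}\gamma+\phi_{yy}\delta)\le K\sigma^{-2}U$. The next two terms are handled by the first part of the lemma. So $|A_x+B_y|\le K\sigma^{-2}U$. We conclude from $4A_xB_y\le(A_x+B_y)^2$.
\end{proof}

Let $\ell=\sqrt{n/\la_0}$. All levels below lie between $\la_0$ and $\la_0e^{s\eps}$. For $1\le a\le2$, put
\[
U(\la,a)=\frac1{n\ell}\sum_{k\le an}\int_{-a\ell}^{a\ell}g^\la_k .
\]

\emph{Step 1: consequences of \eqref{eq:kato}.} Suppose that $U(\la,a)\le U$, and that $n^{-1/2}\le\sigma\le1/4$ with $n$ large. Let $J=[-(a-\sigma)\ell,(a-\sigma)\ell]$ and $n'=(a-\sigma)n$. We claim that, at level $\la$,
\begin{align}
\sup_{x\in J}\sum_{k\le n'}\gamma_k(x)&\le K\sigma^{-2}nU,\label{eq:col}\\
\max_{k\le n'}\int_J\frac{\delta_k}{\la k}&\le K\sigma^{-2}\ell U,\label{eq:row}\\
\frac1{n\ell}\sum_{k\le n'}\int_J\frac{\gamma_k\delta_k}{\la n}&\le K\sigma^{-4}U^2.\label{eq:rh}
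\end{align}
Let $\beta_0=\one_{[-1/2,1/2)}$ and $\beta_2=\beta_0*\beta_0*\beta_0$. Then $\beta_2\ge\beta_0/2$ and $\beta_2''=\beta_0(\cdot+1)-2\beta_0+\beta_0(\cdot-1)$. By \eqref{eq:kato}, the two functions
\[
\sum_{k\in\Z}\gamma_k(\ell x)\beta_0(ny-k),\qquad\frac1{\la_0n}\sum_{k\in\Z}\delta_k(\ell x)\beta_2(ny-k)
\]
satisfy the hypothesis of Lemma~\ref{lem:rh}. Their integrals over $(-a+2/n,a-2/n)^2$ are at most $KU$. This gives \eqref{eq:col} and \eqref{eq:rh}.

For \eqref{eq:row}, let $\phi$ be a cutoff equal to $1$ on $J$ and supported in $(-a\ell,a\ell)$, and put $I_k=\int\phi\delta_k$. Then $I_0=0$ and $\Delta I_k\ge-\int|\phi''|\gamma_k$. So for $k\le m\le an$,
\[
\frac{I_k}k\le\frac{I_m}m+\sum_{j<m}\int|\phi''|\gamma_j\le\frac{I_m}m+K\sigma^{-2}\la_0\ell U .
\]
Averaging over $m\in(n',an]$ proves \eqref{eq:row}.

\emph{Step 2: one step of the iteration.} Let $\tau,\sigma,\theta\ge(\log n)^{-20}$, with $\theta\le\sigma^4$. Put $\la'=\la e^{s\tau}$. We claim that there is $K_1\ge1$, depending only on $C_*$, with the following property for large $n$. If $U(\la,a)\le U$ and $0<U\le\sigma^2\theta^{1/2}/K_1$, then
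\begin{equation}\label{eq:step}
U(\la',a-2\sigma)\le\frac{K_1U^2}{\tau\theta\sigma^4}+\frac{K_1\theta^{1/4}}{\sigma^2}\,U+n^{-7/10}.
\end{equation}
For the rows $k>\theta n$, use Lemma~\ref{lem:point}(d), \eqref{eq:rh} and \eqref{eq:bad}. These rows contribute at most $K\tau^{-1}\theta^{-1}\sigma^{-4}U^2+C(\theta n)^{-3/4}$.

For the rows $k\le\theta n$, Lemma~\ref{lem:point}(b) lets us replace $g^{\la'}$ by $3g^\la$ at a cost of $C\tau^{-4}/n$. By \eqref{eq:row}, the $\delta$ part of $g^\la$ contributes at most $K\theta\sigma^{-2}U$. For the $\gamma$ part, apply Lemma~\ref{lem:axis} with
\[
|x_0|\le(a-2\sigma)\ell,\qquad m=\lceil2\theta n\rceil,\qquad b=\theta^{1/4}\ell\le\sigma\ell,\qquad A=K\sigma^{-2}nU .
\]
Its hypotheses hold by \eqref{eq:col} and the smallness of $U$. With \eqref{eq:row}, it gives
\[
\sum_{k\le\theta n}\gamma_k(x_0)\le2Q(x_0)\le K(\theta^{1/2}+\theta^{1/4})\sigma^{-2}nU+C .
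\]
The error terms add up to at most $n^{-7/10}$ for large $n$. This proves \eqref{eq:step}.

\emph{Step 3: the iteration.} For $j\ge0$, put
\[
\sigma_j=(j+4)^{-2},\qquad\tau_j=\eps\sigma_j,\qquad\theta_j=\big(\sigma_j^2/(4K_1)\big)^4 .
\]
Let $\la_{j+1}=\la_je^{s\tau_j}$, $a_0=2$ and $a_{j+1}=a_j-2\sigma_j$. Since $\sum_j\sigma_j<0.3$, we have $a_j>1.4$. Choose $\kappa$ so that $K_1\kappa2^{-j}\le\sigma_j^5\theta_j/8$ for every $j$. It depends only on $C_*$.

Let $n$ be large, with $U_n(\la_0)\le\kappa\eps$. Let $j_*=O(\log n)$ be the first index with $\kappa\eps2^{-j_*}\le n^{-2/3}$. Suppose that $j<j_*$ and $U(\la_j,a_j)\le U:=\kappa\eps2^{-j}$. Then Step 2 applies, and the three terms in \eqref{eq:step} are at most $U/8$, $U/4$ and $U/8$. By induction, $U(\la_{j_*},a_{j_*})\le n^{-2/3}$.

Let $\la=\la_0e^{s\eps}$. Lemma~\ref{lem:point}(b), with $\tau\in[\eps/2,\eps]$, gives $U(\la,1.4)\le4n^{-2/3}$ for large $n$. By \eqref{eq:row} with $\sigma=1/4$,
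\[
\int_{-\ell}^\ell\frac{\delta^\la_k}k\le C\ell n^{-2/3}\le Cn^{-1/6}\qquad(k\le n).
\]
The function $\delta^\la_k$ does not depend on $n$, and the bound holds for arbitrarily large $n$. Hence $\delta^\la_k\equiv0$. \qed

\section{Application to discrete Gibbsian line ensembles}\label{sec:disc}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
We first derive \eqref{eq:suptight} from \eqref{eq:onept} by the standard resampling argument of \cite{CH14,CH16}. Let $A(x)=\cL^N_1(x)+x^2/2$. Fix $x_0$ and a large $M$, and round all times to $d_N\Z$. By Proposition~\ref{prop:wu}(1), on any interval the top curve dominates a free bridge with the same or lower endpoints.

On the event that $A(x_0\pm3)\ge-M$, compare the top curve with a free bridge on $[x_0-3,x_0+3]$. The chord of $-x^2/2$ on this interval lies within $9/2$ of the parabola. By Proposition~\ref{prop:wu}(2), the probability that also $\inf_{|x-x_0|\le3}A<-2M-5$ is at most $e^{-M^2/4}$ for large $N$.

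For the supremum, let $\chi$ be the first lattice point of $[x_0-3,x_0+3]$ at which $A\ge20M$. Suppose that $\chi$ exists and that $A(x_0+5)\ge-M$. Resample the top curve on $(\chi,x_0+5)$. This is allowed because $\chi$ takes finitely many values and is found by reading the curve from the left. The same comparison shows that $A(x_0+4)>M$ with conditional probability at least $1/3$, for large $N$. Hence
\[
\PP(\chi\text{ exists})\le\PP(A(x_0+5)<-M)+3\,\PP(A(x_0+4)>M).
\]
These two bounds and \eqref{eq:onept} give \eqref{eq:suptight}.

By Proposition~\ref{prop:wu}(3), $\cL^N$ is tight and any subsequential limit $\cL$ is Gibbs. By \eqref{eq:suptight}, the family $\{\cL_1(x)+x^2/2:x\in\R\}$ is tight. So Theorem~\ref{thm:char} applies with $t=1$, and $\cL=\cH^1+\mathfrak a+\mathfrak bx$ with $(\mathfrak a,\mathfrak b)$ independent of $\cH^1$. The family $\{\mathfrak bx:x\in\R\}$ is then tight, which forces $\mathfrak b=0$. This proves (1).

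For (2), the law of $\cL_1(0)=\cH^1_1(0)+\mathfrak a$ is the same for all subsequential limits. The variable $\cH^1_1(0)$ is log-concave, so it has an exponential moment. Its characteristic function is therefore real analytic and has isolated zeros. Thus the law of $\cL_1(0)$ determines that of $\mathfrak a$, and the limit is unique. If $\cL_1(0)$ has the law of $\cH^1_1(0)$, then $\mathfrak a=0$.
\end{proof}

\appendix

\section{Log-concavity}\label{app:lc}

Properties (R1) and (R2) for the O'Connell--Yor and KPZ ensembles are contained in \cite{Wu24}. We give a proof that also covers (R3) and the conditional laws. We use Pr\'ekopa's theorem \cite{Pre} that marginals of log-concave functions are log-concave. We also use that log-concave laws are closed under weak limits, with convergence of all moments \cite{Bor}.

\begin{proof}[Proof of Lemma \ref{lem:reg}]
\emph{Finite volume.} Let $\PP_0$ be the law of finitely many independent Brownian bridges or Brownian motions on $[a,b]$, with fixed starting points. Reweight it by
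\[
W=\Psi(\cL(b))\exp\Big(-\sum_k\int_a^bV_k\Big).
\]
Here $\Psi>0$ is log-concave, and the last curve may interact with a fixed curve below it. The weight $W$ is log-concave in the path. Pr\'ekopa's theorem applies to integrals against $\PP_0$, by polygonal approximation and dominated convergence. This gives (R1).

For $X$ as in (R2), let $\varsigma^2=\operatorname{Var}_0X\le|x-y|\sum c_i^2$. By the Cameron--Martin formula, there is a path $h$ such that
\[
\E_0[e^{\theta X}W]=e^{\theta\E_0X+\theta^2\varsigma^2/2}\,\E_0W(\cL+\theta h).
\]
So $\log\E e^{\theta X}-\theta^2\varsigma^2/2$ is concave in $\theta$. It lies below its tangent at $0$, which gives (R2).

For $Y$ as in (R3), the function $W\exp((1-e^\theta)Y)$ is jointly log-concave in $\theta$ and the path, because $e^\theta Y=\int_Ie^{\theta+u_k}$. So $\log\E\exp((1-e^\theta)Y)$ is concave in $\theta$, and is at most $-\theta\mu$. Setting $z=1-e^\theta$ gives (R3).

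\emph{Limits.} Property (R1) passes to weak limits. So does (R2), by convergence of means and Fatou's lemma. For (R3), let $Y_n$ converge in law to $Y$. The bound $\E e^{-Y_n}\le2^{-\mu_n}$ shows that $\mu_n$ is bounded. Then $\E e^{Y_n/2}$ is bounded, so $\mu_n\to\mu$, and Fatou's lemma applies.

\emph{Conditional laws.} Let $\cL$ be Gibbs. Since $\cT\subset\mathcal F_n$, the law $\PP(\cdot\mid\cT)$ is almost surely Gibbs. By backward martingale convergence, it is almost surely the weak limit of the finite-volume laws $\PP(\cdot\mid\mathcal F_n)$. Hence it is regular.

\emph{The KPZ line ensemble.} Givental's formula (see \cite{OC}) writes $\psi_0$ as a marginal of a log-concave function, so $\psi_0$ is log-concave. By (K2), given $X^N$ on $(0,a]$, its law on $[a,b]$ has the finite-volume form above with $\Psi=\psi_0$. As $a\downarrow0$, these conditional laws converge to the law of $X^N$, by backward martingale convergence and Blumenthal's zero-one law. So $X^N$ satisfies (R1)--(R3). These properties are preserved by translations and common affine shifts, and (K1) finishes the proof.
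\end{proof}

\section{The coupling of gaps}\label{app:coup}

\begin{proof}[Proof of Lemma \ref{lem:kato}]
Write $\tilde\cL=\cH^{1/\la}$ and fix $n$. Sample the values of $\cL$ and $\tilde\cL$ outside $\{1,\dots,n\}\times(-n,n)$ independently, and call this data $\omega$. Let $\|\omega\|$ be the largest absolute value taken by the endpoints and by the two curves of index $n+1$ on $[-n,n]$.

Take a grid of mesh $d$ on $[-n,n]$. In the two conditional laws given $\omega$, replace the integrals in the weight by Riemann sums over the grid. Call the resulting laws $\nu_d$ and $\tilde\nu_d$. Their densities with respect to the free bridges converge to the true densities as $d\to0$. These densities are bounded uniformly in $d$ when $\|\omega\|$ is bounded.

Under $\nu_d$, the values at the interior grid points have a density $e^{-\Phi}$ with $\Phi$ smooth and uniformly convex. This density is invariant for the Langevin equation
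\[
\mathrm d\cL_k(x)=\big(\Delta_d\cL_k+V_k-V_{k-1}\big)(x)\,\mathrm dr+\sqrt{2/d}\,\mathrm dB_{k,x}(r).
\]
Here $\Delta_d$ is the second difference quotient in $x$, and the $B_{k,x}$ are independent Brownian motions. Run this equation for both ensembles with the same Brownian motions, starting from independent samples of $\nu_d$ and $\tilde\nu_d$.

Put $z_k=s(u_k-\tilde u_k)$ and $J_k=s(V_k-\tilde V_k)$. The noise cancels, so
\[
\partial_rz_k=\Delta_dz_k+\Delta J_k\qquad(1\le k<n).
\]
At each point, $z_k$ and $J_k$ have the same sign. Hence, for almost every $r$,
\[
\partial_r(z_k)_+\le\Delta_d(z_k)_++\Delta(J_k)_+ .
\]
Indeed, where $z_k>0$ the central terms are unchanged and the neighboring terms can only increase. Where $z_k\le0$, the right side is nonnegative and the left side vanishes almost everywhere.

Stop the dynamics at an independent uniform time in $[0,1/d]$, and fill in Brownian bridges between the grid points. This gives a coupling of $\nu_d$ and $\tilde\nu_d$. Integrating the last inequality in $r$ shows that, at the interior grid points,
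\[
\Delta_d\E[(z_k)_+\mid\omega]+\Delta\E[(J_k)_+\mid\omega]\ge-d\,\E\big[|z_k|_{r=0}\bigm|\omega\big].
\]
Multiply by $\phi(x)\chi(\|\omega\|)$, where $0\le\phi\in C_c^\infty(-n,n)$ and $0\le\chi\le1$ is continuous with compact support. Sum by parts in $x$ and take expectations.

Let $d\to0$ along a subsequence on which the joint laws converge. The limit is a coupling of $\cL$ and $\tilde\cL$. The bounds on the densities give uniform integrability, so in the limit
\[
\E\Big[\chi(\|\omega\|)\int\big(\phi''(z_k)_++\phi\,\Delta(J_k)_+\big)\Big]\ge0\qquad(1\le k<n).
\]
Now let $\chi\uparrow1$, and then let $n\to\infty$ along a subsequence on which the couplings converge. Both limits are justified by Lemma~\ref{lem:conc}(1), because the marginals are fixed. The same moment bounds give the continuity of $\gamma_k$ and $\delta_k$. The construction does not depend on $s$, so \eqref{eq:kato} holds for both signs.
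\end{proof}

\end{document}
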